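\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ssubset}{\subset\subset}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Harnack inequality on anisotropic minimizing hypersurfaces}
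\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether the Harnack inequality of Bombieri and Giusti extends from area-minimizing boundaries to minimizers of an elliptic anisotropic perimeter. For even integrands it does, in every dimension and across the singular set. We follow the compactness method of Bombieri--Giusti and Guo. The new step is the indecomposability of entire minimizers, which we prove without tangent cones. As applications, we obtain two-sided bounds for the Green function, and a gradient estimate and a Bernstein theorem for entire graphs. Finally, we show that the answer is negative for general integrands. In high dimensions there are real-analytic integrands, arbitrarily close to area, with a minimizing cone made of two cones that meet only at the vertex. For these integrands the analogue of Simon's strict maximum principle fails as well.
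\end{abstract}

\maketitle

\section{Introduction}

In 1972, Bombieri and Giusti \cite{BG} proved a scale-invariant Harnack inequality for elliptic equations on an area-minimizing boundary, valid across the singular set. It is a basic tool for entire minimal graphs \cite{BG,Fa}, for the strict maximum principle \cite{Sim87} and for the smoothing of minimizing cones \cite{Wang}. Guo \cite{Guo} localized the mechanism. On a stationary varifold, the inequality holds near any point at which all blow-up limits are indecomposable, and it then controls the Green function with its pole at that point.

In this paper we ask whether the theorem of Bombieri and Giusti holds for minimizers of
\[
P_\Phi(E;W)=\int_{\partial^*E\cap W}\Phi(\nu_E)\,d\HH^n,\qquad E\subset\R^{n+1},
\]
where $\Phi$ is an elliptic integrand and $\nu_E$ is the outer normal. To our knowledge this has been open for all $n\ge3$, which is the range where singularities occur \cite{Mor}. The known proof uses the monotonicity formula to reduce indecomposability to a statement about minimal hypersurfaces of the sphere, and that formula is special to area \cite{All}. Recent work has found ways around this difficulty for Bernstein theorems under growth conditions \cite{DY,Y2} and for half-space theorems \cite{DMYZ,Y1}. We show that the answer is yes if $\Phi$ is even, and no in general.

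\subsection{Indecomposability and the Harnack inequality}
Let $n\ge2$. An \emph{elliptic integrand} is a positively one-homogeneous function $\Phi$ on $\R^{n+1}$, positive and smooth away from $0$, such that $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\neq0$. It is \emph{even} if $\Phi(-\nu)=\Phi(\nu)$, that is, if the energy of a hypersurface does not depend on its orientation.

\begin{definition}
A set $E$ of locally finite perimeter in an open set $U$ is a \textbf{minimizer} in $U$ if $P_\Phi(E;W)\le P_\Phi(E';W)$ whenever $W$ is open and $E\triangle E'\ssubset W\ssubset U$. It is \textbf{entire} if $U=\R^{n+1}$ and $\partial E\ne\emptyset$. It is \textbf{indecomposable} if the regular part of $\partial E\cap U$ is connected.
\end{definition}

\begin{theorem}\label{thm.indec}
If $\Phi$ is an even elliptic integrand, then every entire minimizer is indecomposable.
\end{theorem}

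With Theorem~\ref{thm.indec}, the class of all entire minimizers can take over the role that tangent cones play in \cite{Guo}. On $\Sigma=\partial E\cap U$ we consider operators
\begin{equation}\label{operator}
Lu=\Div_\Sigma(\cA\nabla^\Sigma u),\qquad \Lambda^{-1}\le \cA\le\Lambda,
\end{equation}
where $\cA$ is a measurable field of symmetric endomorphisms of $T\Sigma$. Our first main result is the following.

\begin{theorem}\label{thm.harnack}
Let $\Phi$ be an even elliptic integrand. There is $\beta=\beta(n,\Phi)\in(0,1)$ such that the following holds whenever $E$ is a minimizer in $B_r(x)$ and $x\in\Sigma=\partial E\cap B_r(x)$.

(i) For every Lipschitz function $f$,
\[
\min_{t\in\R}\Big(\int_{\Sigma\cap B_{\beta r}(x)}|f-t|^{\frac n{n-1}}d\HH^n\Big)^{\frac{n-1}n}\le C(n,\Phi)\int_{\Sigma}|\nabla^\Sigma f|\,d\HH^n .
\]

(ii) If $0\le u\in W^{1,2}_{\rm loc}(\Sigma)$ and $Lu=0$, then $u$ is locally H\"older continuous on $\Sigma$ and
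\[
\sup_{\Sigma\cap B_{\beta r}(x)}u\le C(n,\Phi,\Lambda)\inf_{\Sigma\cap B_{\beta r}(x)}u .
\]
\end{theorem}

To prove Theorem~\ref{thm.indec} we study the distance $d$ from one component of the boundary, viewed as a function on another component. For minimal hypersurfaces, the use of such a distance as a supersolution appears in work of Ilmanen \cite{Ilm} and of Colding and Minicozzi \cite{CM}. We do not derive a differential inequality for $d$ on the hypersurface. Instead, a comparison argument gives the energy estimate that a supersolution would satisfy (Lemma~\ref{caccioppoli}). As in De Giorgi's method, we combine it with the Sobolev inequality. It follows that at suitable scales the two components are very close to each other on a set of definite measure. This is impossible, because limits of minimizing boundaries have multiplicity one.

\subsection{The Green function and its consequences}
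As in \cite{Guo}, the method of Gr\"uter and Widman \cite{GW} produces a Green function with an arbitrary pole, and the Harnack inequality bounds it from below.

\begin{theorem}\label{thm.green}
Let $n\ge3$, let $\Phi$ be an even elliptic integrand and let $\Sigma$ be the boundary of an entire minimizer. For every $x\in\Sigma$, regular or singular, there is a solution of $-LG(x,\cdot)=\delta_x$ on $\Sigma$ such that, with $C=C(n,\Phi,\Lambda)$,
\[
C^{-1}|x-y|^{2-n}\le G(x,y)\le C|x-y|^{2-n}\qquad\text{for all }y\in\Sigma\setminus\{x\}.
\]
\end{theorem}

\begin{corollary}\label{cor.graphs}
Let $n\ge3$ and let $\Phi$ be an even elliptic integrand. Let $u\in C^\infty(\R^n)$ solve the Euler--Lagrange equation of $\int\Phi(-\nabla u,1)$.

(i) There is $C=C(n,\Phi,u)$ such that $|\nabla u(x)|\le C(1+|x|+|u(x)|)^{n-2}$.

(ii) If each of $\partial_1u,\dots,\partial_{n-3}u$ is bounded on one side, then $u$ is affine.
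\end{corollary}

For area, (i) is the estimate of \cite{Guo}, and (ii) is known with $n-7$ derivatives by work of Farina \cite{Fa}. For $n=3$, (ii) is Simon's theorem \cite{Sim77}. Nonaffine entire anisotropic minimal graphs exist already for $n=4$ \cite{MY}.

\subsection{Decomposable minimizers}
Interior regularity theory does not distinguish between even and non-even integrands. Our second main result shows that the Harnack inequality does.

\begin{theorem}\label{thm.example}
Let $\delta>0$ and $m\ge 2$. For every sufficiently large even number $n$, there are an elliptic integrand $\Phi$ on $\R^{n+1}$ and disjoint nonempty open cones $E_1,E_2$ with the following properties.
\begin{enumerate}
\item[(i)] $\Phi$ is real-analytic away from $0$, and $\|\Phi-1\|_{C^m(\SSS^n)}<\delta$.
\item[(ii)] $\partial E_1$ and $\partial E_2$ are smooth away from $0$, and $\partial E_1\cap\partial E_2=\{0\}$.
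\item[(iii)] $E_1$, $E_2$ and $E_1\cup E_2$ are entire minimizers of $P_\Phi$.
\end{enumerate}
For this $\Phi$, the conclusion of Theorem~\ref{thm.indec} and both conclusions of Theorem~\ref{thm.harnack} are false.
\end{theorem}

Simon's strict maximum principle \cite{Sim87} states that two area-minimizing hypersurfaces with disjoint regular parts are disjoint. By (ii) and (iii), this statement does not extend to general elliptic integrands either. The cones are explicit perturbations of Lawson's cones \cite{Law}, and we prove that they minimize by adapting Lawlor's vanishing calibrations \cite{Lawlor}. We do not know the smallest dimension in which such an example exists.

The paper is organized as follows. Section~\ref{sec.prelim} collects known facts about minimizers. In Section~\ref{sec.indec} we prove Theorem~\ref{thm.indec}. In Sections~\ref{sec.harnack} and~\ref{sec.green} we adapt the arguments of \cite{BG,Guo,GW} to obtain Theorems~\ref{thm.harnack} and~\ref{thm.green} and Corollary~\ref{cor.graphs}. Section~\ref{sec.example}, which can be read independently, contains the proof of Theorem~\ref{thm.example}.

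\section{Preliminaries}\label{sec.prelim}

\subsection{Notation and basic concepts}
We refer to \cite{Mag,Sim} for sets of finite perimeter and for currents. We use the following notation.

$B_r(x)$: the open ball in $\R^{n+1}$, written $B_r$ if $x=0$;

$T_E$: the current $\partial\cur{E}$ in the open set $U$ under consideration;

$\|S\|$, $\M_W(S)$: the weight measure of a current $S$ and its mass in $W$;

$\Phi_W(S)$: the energy $\int_W\Phi(\nu_S)\,d\|S\|$ of a rectifiable $n$-current with unit normal $\nu_S$, so that $\Phi_W(T_E)=P_\Phi(E;W)$;

$\reg\Sigma$, $\sing\Sigma$: the set where $\Sigma$ is locally a smooth hypersurface, and its complement in $\Sigma$;

$\nabla^\Sigma f$: the tangential gradient of $f$ on $\reg\Sigma$.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $\Phi$. By ellipticity and Taylor's formula, for unit vectors $p,\nu$ and any $q\in\R^{n+1}$,
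\begin{align}
\Phi(\nu)-D\Phi(p)\cdot\nu&\ge c|\nu-p|^2,\label{ell.lower}\\
\Phi(p+q)-D\Phi(p)\cdot(p+q)&\le C|q|^2.\label{ell.upper}
\end{align}
We also use that $P_\Phi$ is lower semicontinuous and satisfies
\begin{equation}\label{submodular}
P_\Phi(A\cup A';W)+P_\Phi(A\cap A';W)\le P_\Phi(A;W)+P_\Phi(A';W).
\end{equation}

\subsection{Minimizers of elliptic integrands}
In this subsection $\Phi$ need not be even. We represent a minimizer $E$ in $U$ by the open set of points having a neighborhood in which $E$ has full measure. Then $\Sigma=\partial E\cap U$ is the support of $T_E$. The following facts are standard. See \cite[Section 2]{DPM} for the density bounds and compactness, and \cite{SSA,Bom} for the regularity statements.

\begin{proposition}\label{facts}
Let $E$ be a minimizer in $U$, and let $\mu=\HH^n\llcorner\Sigma$.
\begin{enumerate}
\item[(i)] $\|T_E\|=\mu$, and $cr^n\le\mu(B_r(x))\le Cr^n$ if $x\in\Sigma$ and $B_r(x)\subset U$.
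\item[(ii)] $\HH^{n-2}(\sing\Sigma)=0$.
\item[(iii)] Let $E_j$ be minimizers in open sets that exhaust $\R^{n+1}$. A subsequence converges in $L^1_{\rm loc}$ to a minimizer $E_\infty$ in $\R^{n+1}$, and $\|T_{E_j}\|\to\|T_{E_\infty}\|$ as Radon measures. Every point of $\reg\partial E_\infty$ has a neighborhood in which, for large $j$, the boundaries $\partial E_j$ are connected smooth graphs converging smoothly to $\partial E_\infty$.
\end{enumerate}
\end{proposition}

The next lemma is also well known. It replaces the isoperimetric inequality for stationary varifolds used in \cite{Guo}.

\begin{lemma}\label{pieces}
Let $U$ be a ball or $\R^{n+1}$, let $E$ be a minimizer in $U$, and let $S=T_E\llcorner A$ for a Borel set $A$.

(i) $\Phi_W(S)\le\Phi_W(S+Y)$ for every integral $n$-cycle $Y$ with $\spt Y\ssubset W\ssubset U$.

(ii) If $\spt S\ssubset U$, then $\M(S)^{\frac{n-1}n}\le\gamma\M(\partial S)$, where $\gamma=\gamma(n,\Phi)$.
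\end{lemma}

\begin{proof}
(i) We may enlarge $W$ to a ball. Then $Y$ is the boundary of an integer-valued $BV$ function $f$ with compact support in $W$. By the coarea formula and minimality,
\[
\Phi_W(T_E+Y)\ge P_\Phi(\{1_E+f\ge1\};W)\ge\Phi_W(T_E)=\Phi_W(S)+\Phi_W(T_E-S).
\]
The left side is at most $\Phi_W(S+Y)+\Phi_W(T_E-S)$.

(ii) We may assume $\M(\partial S)<\infty$. By \cite[\S30]{Sim}, $S$ is integral and there is an integral current $S'$ with $\partial S'=\partial S$ and $\M(S')\le C\M(\partial S)^{n/(n-1)}$. After a projection, $S'$ is supported in the convex hull of $\spt S$. Apply (i) with $Y=S'-S$.
\end{proof}

\subsection{Sobolev functions on minimizers}
For Lipschitz $f$ and open $W\subset U$, slicing \cite[\S28]{Sim} gives
\begin{equation}\label{slicing}
\int_\R\M_W\big(\partial(T_E\llcorner\{f>t\})\big)\,dt\le\int_W|\nabla^\Sigma f|\,d\mu .
\end{equation}
Moreover $\|f\|_{L^{n/(n-1)}(\mu)}\le\int_0^\infty\mu(\{|f|>t\})^{(n-1)/n}dt$. So if $U$ is a ball or $\R^{n+1}$ and $f$ has compact support in $U$, Lemma~\ref{pieces} yields
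\begin{equation}\label{sobolev}
\Big(\int|f|^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}\le\gamma\int|\nabla^\Sigma f|\,d\mu .
\end{equation}

We let $W^{1,2}_{\rm loc}(\Sigma)$ be the space of functions which, on each open $W\ssubset U$, are limits of Lipschitz functions in the norm $(\int_W f^2+|\nabla^\Sigma f|^2d\mu)^{1/2}$. We write $Lu\le0$ if $\int\cA\nabla^\Sigma u\cdot\nabla^\Sigma\phi\,d\mu\ge0$ for all Lipschitz $\phi\ge0$ with compact support in $U$. The relations $Lu\ge0$ and $Lu=0$ are defined in the same way. Suprema and infima of Sobolev functions are essential ones.

\section{Indecomposability of entire minimizers}\label{sec.indec}

\subsection{The distance to a minimizer}
The following lemma expresses in weak form that the parallel sets of a minimizer have mean curvature of one sign. It uses only translation invariance.

\begin{lemma}\label{distance}
Let $F$ be an entire minimizer and $d=\dist(\cdot,F)$. Put $Z=D\Phi(\nabla d)$ a.e.\ on $\{d>0\}$ and $Z=0$ on $\overline F$. Then for every Lipschitz $\phi\ge0$ with compact support,
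\[
\int_{\R^{n+1}} Z\cdot\nabla\phi\,dx+\int_{\overline F}\Phi(\nabla\phi)\,dx\ge0 .
\]
\end{lemma}

\begin{proof}
Fix a ball $W$ containing $\spt\phi$. For a.e.\ $t>0$, the set $A_0=\{d+\phi<t\}$ has locally finite perimeter. Let $\{y_j\}$ be a dense sequence in $B_t$, and put $F_j=F+y_j$ and $A_j=A_{j-1}\cup F_j$. Since $F$ is open, $A_j$ increases to $\{d<t\}$.

We have $F_j\setminus A_{j-1}\subset\spt\phi$, so $P_\Phi(F_j;W)\le P_\Phi(F_j\cap A_{j-1};W)$. By \eqref{submodular}, $P_\Phi(A_j;W)\le P_\Phi(A_{j-1};W)$. Letting $j\to\infty$ gives
\[
P_\Phi(\{d<t\};W)\le P_\Phi(\{d+\phi<t\};W).
\]
Integrating in $t$, we get $\int_W\Phi(\nabla d)\le\int_W\Phi(\nabla d+\nabla\phi)$. Now replace $\phi$ by $s\phi$ and differentiate at $s=0^+$, using that $|\nabla d|=1$ a.e.\ on $\{d>0\}$ and $\nabla d=0$ a.e.\ on $\overline F$.
\end{proof}

\subsection{Disjoint minimizers come close on a large set}
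In this subsection $\Phi$ is even, and $E,F$ are disjoint entire minimizers with $\HH^n(\partial E\cap\partial F)=0$. We write $\Sigma=\partial E$, $\mu=\HH^n\llcorner\Sigma$, $d=\dist(\cdot,F)$ and
\[
V(h,R)=\mu\big(B_R\cap\{d<h\}\big).
\]

\begin{lemma}[Caccioppoli inequality]\label{caccioppoli}
For $0<h\le R$,
\[
\int_{B_{2R}\cap\{d<2h\}}|\nabla^\Sigma d|^2d\mu\le C\,\frac{h^2}{R^2}\,V(4h,7R).
\]
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B_{3R})$ with $0\le\eta\le1$, $\eta=1$ on $B_{2R}$ and $|\nabla\eta|\le2/R$. Put $w=(3h\eta-d)_+$. Let $\rho_\epsilon$ be a radial mollifier and $u_\epsilon=\rho_\epsilon*1_E$. Lemma~\ref{distance} with $\phi=wu_\epsilon$ gives
\begin{equation}\label{three.terms}
0\le\int u_\epsilon Z\cdot\nabla w\,dx+\int wZ\cdot\nabla u_\epsilon\,dx+\int_{\overline F}\Phi(\nabla(wu_\epsilon))\,dx .
\end{equation}
As $\epsilon\to0$, the first term tends to $\int_EZ\cdot\nabla w\,dx$. The third tends to $0$, because $E\cap\overline F=\emptyset$, $\mu(\overline F)=0$ and $|\nabla u_\epsilon|\le\rho_\epsilon*\mu$. The second term equals
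\[
\int\rho_\epsilon(y)\int w(x+y)\,Z(x+y)\cdot(-\nu_E(x))\,d\mu(x)\,dy .
\]
Write $d_y=d(\cdot+y)$. By Fubini's theorem, for a.e.\ $y$ the function $d_y$ is differentiable at $\mu$-a.e.\ $x$. At such a point,
\[
Z(x+y)\cdot(-\nu_E)\le\Phi(-\nu_E)-c|\nabla^\Sigma d_y|^2 .
\]
This follows from \eqref{ell.lower} if $d_y(x)>0$, and is trivial if $d_y(x)=0$, since then $\nabla d_y(x)=0$. As $y\to0$, the $1$-Lipschitz functions $d_y$ converge uniformly to $d$. By lower semicontinuity of the weighted Dirichlet integral on $\reg\Sigma$, \eqref{three.terms} therefore implies
\begin{equation}\label{from.F}
c\int w|\nabla^\Sigma d|^2d\mu\le\int w\,\Phi(-\nu_E)\,d\mu+\int_EZ\cdot\nabla w\,dx .
\end{equation}

Next we compare $E$ with $E\cap\{w<t\}$. For a.e.\ $t>0$,
\[
\int_{\{w>t\}}\Phi(\nu_E)\,d\mu\le\int_{E\cap\{w=t\}}\Phi\Big(\frac{\nabla w}{|\nabla w|}\Big)d\HH^n .
\]
We integrate in $t$ and use that $\Phi$ is even, to obtain $\int w\,\Phi(-\nu_E)\,d\mu\le\int_E\Phi(-\nabla w)\,dx$. Almost everywhere on $E\cap\{w>0\}$ we have $-\nabla w=\nabla d-3h\nabla\eta$ and $Z=D\Phi(\nabla d)$. Hence \eqref{from.F} and \eqref{ell.upper} give
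\begin{equation}\label{second.order}
c\int w|\nabla^\Sigma d|^2d\mu\le\int_E\big(\Phi(-\nabla w)+Z\cdot\nabla w\big)dx\le C\frac{h^2}{R^2}\,\big|E\cap\{w>0\}\big| .
\end{equation}

It remains to estimate the volume. Let $x\in E\cap\{w>0\}$. The segment from $x$ to a nearest point of $\overline F$ has length less than $3h$ and meets $\Sigma$. So $x$ lies within distance $3h$ of $\Sigma\cap B_{6R}\cap\{d<3h\}$. Choose a maximal $2h$-separated subset $\{x_1,\dots,x_N\}$ of the latter set. The balls $B_{5h}(x_i)$ cover $E\cap\{w>0\}$. The balls $B_h(x_i)$ are disjoint and lie in $B_{7R}\cap\{d<4h\}$, so $Nh^n\le CV(4h,7R)$ by Proposition~\ref{facts}(i). Thus $|E\cap\{w>0\}|\le ChV(4h,7R)$. Since $w\ge h$ on $B_{2R}\cap\{d<2h\}$, the lemma follows from \eqref{second.order}.
\end{proof}

\begin{proposition}\label{close}
There is $\delta_0=\delta_0(n,\Phi)>0$ such that for every $\theta\in(0,1]$,
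\[
v(\theta):=\sup_{R>0}R^{-n}V(\theta R,R)\ge\delta_0 .
\]
\end{proposition}

\begin{proof}
Let $h=\theta R$. Take $\zeta\in C_c^\infty(B_{2R})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_R$ and $|\nabla\zeta|\le2/R$. We apply \eqref{sobolev} to $\zeta\min\{1,(2-d/h)_+\}$, and then the Cauchy--Schwarz inequality and Lemma~\ref{caccioppoli}:
\[
V(h,R)^{\frac{n-1}n}\le\frac Ch\int_{B_{2R}\cap\{d<2h\}}|\nabla^\Sigma d|\,d\mu+\frac CRV(2h,2R)\le\frac CRV(4h,7R).
\]
Since $V(4\theta R,7R)\le(7R)^nv(\theta)$, taking the supremum over $R$ gives $v(\theta)^{(n-1)/n}\le Cv(\theta)$. By Proposition~\ref{facts}(i), $v(\theta)$ is finite. It is positive, because $B_R\cap\{d<\theta R\}$ increases to $\R^{n+1}$ as $R\to\infty$. Therefore $v(\theta)\ge C^{-n}$.
\end{proof}

\subsection{Connectedness of the regular set}

\begin{proof}[Proof of Theorem~\ref{thm.indec}]
Suppose that $D$ is an entire minimizer and that $M_1\neq M_2$ are components of $\reg\partial D$. We first produce disjoint minimizers bounded by $\overline{M_1}$ and $\overline{M_2}$.

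The boundary of $T_D\llcorner M_i$ is supported in $\sing\partial D$. Since $\HH^{n-1}(\sing\partial D)=0$ and the upper density bound holds, the usual cutoff argument shows that this boundary vanishes. By the decomposition theorem \cite[27.6]{Sim}, $T_D\llcorner M_i$ is a sum of boundaries of sets whose weight measures add up to $\HH^n\llcorner M_i$. By the constancy theorem, each summand is an integer multiple of $T_D\llcorner M_i$. Hence exactly one summand is nonzero. We obtain sets $E,F$ with $T_E=T_D\llcorner M_1$ and $T_F=T_D\llcorner M_2$. They are entire minimizers by Lemma~\ref{pieces}(i), and $\partial E=\overline{M_1}$, $\partial F=\overline{M_2}$.

Since $\Phi$ is even, the complements of $E$ and $F$ are minimizers too. The connected set $M_2$ does not meet $\partial E$, so after replacing $E$ by its complement if necessary, $M_2\cap\overline E=\emptyset$. In the same way we arrange $M_1\cap\overline F=\emptyset$. Then the open set $E\cap F$ has its boundary in $\sing\partial D$ and does not meet $M_1$. The complement of $\sing\partial D$ in $\R^{n+1}$ is connected and dense, so $E\cap F=\emptyset$. Also $\partial E\cap\partial F\subset\sing\partial D$. Thus Proposition~\ref{close} applies.

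Taking $\theta=1/j$, we find $R_j>0$ such that
\[
A_j=\big\{x\in B_1\cap R_j^{-1}M_1:\ \dist(x,R_j^{-1}M_2)<1/j\big\}
\]
satisfies $\HH^n(A_j)\ge\delta_0/2$. Pass to a subsequence so that $D_j=R_j^{-1}D\to D_\infty$ as in Proposition~\ref{facts}(iii), and so that $\HH^n\llcorner A_j$ converges to a measure $\sigma$. Then $0\neq\sigma\le\|T_{D_\infty}\|$, so $\spt\sigma$ contains a point $x\in\reg\partial D_\infty$. For large $j$, every fixed neighborhood of $x$ meets both $R_j^{-1}M_1$ and $R_j^{-1}M_2$. But in some neighborhood of $x$, the set $\partial D_j$ is a connected smooth graph, and so lies in a single component of $\reg\partial D_j$. This is a contradiction.
\end{proof}

\section{Harnack inequality on minimizing boundaries}\label{sec.harnack}

In this section $\Phi$ is even. We follow the compactness argument of \cite[Theorem 2]{BG} and \cite[Section 3]{Guo}.

\begin{theorem}[Relative isoperimetric inequality]\label{relative}
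There is $\beta_0=\beta_0(n,\Phi)\in(0,1)$ such that if $E$ is a minimizer in $B_r(x)$, $x\in\Sigma$ and $A$ is a Borel set, then
\[
\M_{B_r(x)}\big(\partial(T_E\llcorner A)\big)\ge\frac1{2\gamma}\min\big\{\mu(B_{\beta_0r}(x)\cap A),\ \mu(B_{\beta_0r}(x)\setminus A)\big\}^{\frac{n-1}n}.
\]
\end{theorem}

\begin{proof}
Suppose that the statement fails for $\beta_0=j^{-2}$, for every $j\ge2$. After translating and scaling, we have minimizers $E_j$ in $B_j$ with $0\in\partial E_j$, and currents $S_j^1=T_{E_j}\llcorner A_j$ and $S_j^2=T_{E_j}-S^1_j$, such that for $i=1,2$
\begin{equation}\label{small.boundary}
\M_{B_j}(\partial S^i_j)<\frac1{2\gamma}\|S_j^i\|(B_{1/j})^{\frac{n-1}n}\le Cj^{1-n}.
\end{equation}
Let $m(t)=\|S^i_j\|(B_t)$. For a.e.\ $t\in(1/j,j)$, Lemma~\ref{pieces}(ii) and slicing give
\[
m(t)^{\frac{n-1}n}\le\gamma\M_{B_j}(\partial S^i_j)+\gamma m'(t)\le\tfrac12m(t)^{\frac{n-1}n}+\gamma m'(t).
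\]
Since $m(1/j)>0$, integration yields $\|S_j^i\|(B_1)\ge(4\gamma n)^{-n}$.

Pass to a subsequence such that $E_j\to E_\infty$ as in Proposition~\ref{facts}(iii), $\|S_j^i\|\to\mu^i$ as measures, and $S^i_j\to S^i$ as currents. By the compactness theorem \cite[27.3]{Sim} and \eqref{small.boundary}, $S^1$ and $S^2$ are integer rectifiable cycles. We have $S^1+S^2=T_{E_\infty}$ and $\|S^i\|\le\mu^i$, while
\[
\mu^1+\mu^2=\|T_{E_\infty}\|\le\|S^1\|+\|S^2\|.
\]
Thus $\|S^i\|=\mu^i\neq0$. By Theorem~\ref{thm.indec} and the constancy theorem, $S^i=k_iT_{E_\infty}$ with nonzero integers $k_i$. This contradicts $|k_1|+|k_2|=1$.
\end{proof}

\begin{corollary}[Neumann--Sobolev inequality]\label{neumann}
Theorem~\ref{thm.harnack}(i) holds with $\beta=\beta_0$.
\end{corollary}

\begin{proof}
Let $t$ be a median of $f$ with respect to $\mu\llcorner B_{\beta_0r}(x)$. Apply Theorem~\ref{relative} to $A=\{f>s\}$, integrate separately over $s>t$ and $s<t$, and use \eqref{slicing}.
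\end{proof}

\begin{theorem}[Weak Harnack inequality]\label{weak.harnack}
Let $E$ be a minimizer in $B_r(x)$ with $x\in\Sigma$, and let $0\le u\in W^{1,2}_{\rm loc}(\Sigma)$. With $C=C(n,\Phi,\Lambda)$,
\begin{align}
\sup_{\Sigma\cap B_{r/2}(x)}u&\le C\fint_{B_r(x)}u\,d\mu&&\text{if }Lu\ge0,\label{sub}\\
\fint_{B_{\beta_0r/4}(x)}u\,d\mu&\le C\inf_{\Sigma\cap B_{\beta_0r/4}(x)}u&&\text{if }Lu\le0.\label{super}
\end{align}
\end{theorem}

\begin{proof}
The argument of \cite{BG} uses the hypersurface only through the density bounds, the Sobolev inequality and the Neumann--Sobolev inequality. We have these from Proposition~\ref{facts}(i), \eqref{sobolev} and Corollary~\ref{neumann}. We recall the steps.

Moser's iteration with \eqref{sobolev} gives \eqref{sub}. For \eqref{super} we may add a small constant to $u$. The same iteration then bounds $\sup u^{-1}$ and $\fint u$ by the $L^p$ means of $u^{-1}$ and $u$, for small $p>0$, on a larger concentric ball. Testing with $\eta^2/u$, where $\eta$ is a cutoff function, gives $\int_{B_{r/2}(x)}|\nabla^\Sigma\log u|^2d\mu\le Cr^{n-2}$. By Corollary~\ref{neumann} there is $t\in\R$ with
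\[
\fint_{B_{\beta_0r/2}(x)}|\log u-t|\,d\mu\le C.
\]
The abstract John--Nirenberg lemma \cite[Theorem 4]{BG} combines these estimates into $\fint u\le Ce^{t}$ and $\sup u^{-1}\le Ce^{-t}$ on $B_{\beta_0r/4}(x)$. This is \eqref{super}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.harnack}]
Take $\beta=\beta_0/8$. Part (i) follows from Corollary~\ref{neumann}. The inequality in (ii) follows from \eqref{sub} on $B_{\beta_0r/4}(x)$ and \eqref{super}. It holds on all smaller balls centered on $\Sigma$, so it implies decay of oscillation and H\"older continuity, as in \cite[Section 8.9]{GT}.
\end{proof}

\section{Green functions on entire minimizers}\label{sec.green}

In this section $n\ge3$, $\Phi$ is even, $\Sigma$ bounds an entire minimizer, and constants may depend on $\Lambda$. For a nonnegative supersolution on all of $\Sigma$, inequality \eqref{super} holds on every ball centered on $\Sigma$.

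\subsection{Global upper and lower bounds}
By $-LG(x,\cdot)=\delta_x$ we mean that $G(x,\cdot)$ belongs to $W^{1,2}_{\rm loc}(\Sigma\setminus\{x\})$, that its gradient is in $L^1_{\rm loc}(\mu)$, and that
\begin{equation}\label{delta}
\int\cA\nabla^\Sigma G(x,\cdot)\cdot\nabla^\Sigma\phi\,d\mu=\phi(x)
\end{equation}
for all Lipschitz $\phi$ with compact support.

\begin{proof}[Proof of Theorem~\ref{thm.green}]
Assume $x=0$. Let $H$ be the completion of the compactly supported Lipschitz functions on $\Sigma$ in the norm $\|\nabla^\Sigma\phi\|_{L^2(\mu)}$. By \eqref{sobolev}, $H$ embeds in $L^{2n/(n-2)}(\mu)$. So for $\rho>0$ there is $G^\rho\in H$ with
\[
\int\cA\nabla^\Sigma G^\rho\cdot\nabla^\Sigma\phi\,d\mu=\fint_{B_\rho}\phi\,d\mu\qquad\text{for all }\phi\in H.
\]
Testing with the negative part shows $G^\rho\ge0$. Testing with $\min\{G^\rho,t\}$ shows $\mu(\{G^\rho>t\})\le Ct^{-n/(n-2)}$. Hence $\int_{B_r(y)}G^\rho d\mu\le Cr^2$ for all $y\in\Sigma$ and $r>0$, and \eqref{sub} gives
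\[
G^\rho(y)\le C|y|^{2-n}\qquad\text{for }|y|\ge2\rho.
\]

Now let $r\ge2\rho$, and test with a cutoff function equal to $1$ on $B_{2r}$ and to $0$ outside $B_{3r}$. Using the usual Caccioppoli inequality, then \eqref{sub}, and then \eqref{super}, we get
\begin{align*}
1\le\frac Cr\int_{B_{3r}\setminus B_{2r}}|\nabla^\Sigma G^\rho|\,d\mu&\le Cr^{n-2}\sup_{\Sigma\cap B_{4r}\setminus B_r}G^\rho\\
&\le Cr^{n-2}\fint_{B_{5r}}G^\rho d\mu\le Cr^{n-2}\inf_{\Sigma\cap B_{5r}}G^\rho .
\end{align*}

By the H\"older and Caccioppoli estimates, along a sequence $\rho\to0$ the functions $G^\rho$ converge locally uniformly and weakly in $W^{1,2}_{\rm loc}$ on $\Sigma\setminus\{0\}$. The limit $G(0,\cdot)$ satisfies both bounds. Also $\int_{B_{2r}\setminus B_r}|\nabla^\Sigma G(0,\cdot)|\,d\mu\le Cr$, so the gradient is locally integrable. Identity \eqref{delta} passes to the limit when $\phi$ is constant near $0$. Any other $\phi$ can be made constant near $0$ by changing it in an arbitrarily small ball, keeping $\phi(0)$ fixed and the Lipschitz constant bounded. This proves \eqref{delta} in general.
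\end{proof}

\subsection{Entire graphs}

\begin{proof}[Proof of Corollary~\ref{cor.graphs}]
Assume $u(0)=0$. Let $E$ be the subgraph of $u$, let $\Sigma=\partial E$, and let $\nu$ be the upward normal. The field $D\Phi(\nu)$, extended to be constant in $x_{n+1}$, calibrates $E$. So $E$ is an entire minimizer. For $e\in\R^{n+1}$, the function $w=\nu\cdot e$ solves the Jacobi equation
\[
\Div_\Sigma\big(D^2\Phi(\nu)\nabla^\Sigma w\big)+\tr\big(D^2\Phi(\nu)(d\nu)^2\big)w=0,
\]
see \cite[Sections 2--3]{DY}. Thus $Lw\le0$ whenever $w\ge0$, where $L$ is the operator \eqref{operator} with $\cA=D^2\Phi(\nu)$.

(i) Take $w=\nu\cdot e_{n+1}=(1+|\nabla u|^2)^{-1/2}$. Choose $\kappa>0$ with $w\ge\kappa G(0,\cdot)$ on $\Sigma\cap\partial B_1$. Since $G(0,\cdot)$ tends to $0$ at infinity, the maximum principle gives $w\ge\kappa G(0,\cdot)$ on $\Sigma\setminus B_1$. The lower bound in Theorem~\ref{thm.green} proves (i).

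(ii) For $1\le i\le n-3$, the hypothesis provides a vector $f_i=\pm e_i+C_ie_{n+1}$ with $\nu\cdot f_i>0$. Put $f_0=e_{n+1}$. If $\inf_\Sigma\nu\cdot f_i>0$ for some $i$, then $\Sigma$ is an entire Lipschitz graph in the direction $f_i$. The derivatives of the graphing function are bounded entire solutions of a uniformly elliptic equation in divergence form. They are therefore constant, and $\Sigma$ is a hyperplane.

Otherwise, \eqref{super} gives $\fint_{B_R}\nu\cdot f_i\,d\mu\to0$ as $R\to\infty$, for all $i$. Let $E_\infty$ be a limit of $R_j^{-1}E$ with $R_j\to\infty$. It is invariant under translation in the $n-2$ independent directions $f_0,\dots,f_{n-3}$. Its cross-section is an entire minimizer in $\R^3$ for the restricted integrand, and hence a half-space by the curvature estimate of \cite{SSA}. By Proposition~\ref{facts}(iii), $R_j^{-1}\Sigma$ converges smoothly to a hyperplane near $0$. Scaling back, $|d\nu|\le C/R_j$ on $\Sigma\cap B_{cR_j}$, with $c,C$ independent of $j$. So $\Sigma$ is a hyperplane.
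\end{proof}

\section{Decomposable minimizers}\label{sec.example}

We now prove Theorem~\ref{thm.example}. Let $k\ge1$ and $n=2k+2$. We write points of $\R^{n+1}$ as $(x,y,z)\in\R^{k+1}\times\R^{k+1}\times\R$, and put
\[
a=\Big(\frac{k+1}{2k+1}\Big)^{1/2},\qquad b=\Big(\frac k{2k+1}\Big)^{1/2},\qquad \mathsf R(x,y,z)=(y,x,-z).
\]
The region $\{b^2(|x|^2+z^2)<a^2|y|^2\}$ is bounded by a Lawson cone. For large $k$, it overlaps its image under $\mathsf R$ only near $\{|x|=|y|,\ z=0\}$. We will deform the integrand so that the first region moves up and the second moves down.

The size $\epsilon>0$ of the deformation is chosen first, and $k$ is then taken large. Derivatives are measured in operator norm, here and in Theorem~\ref{thm.example}(i). All constants and all smallness conditions on $\epsilon$ in this section are independent of $k$.

\subsection{The integrand}
Define the polynomial
\[
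\chi(\sigma,\tau)=(\sigma-\tau)\big(12a^2b^2-3a^4+(3a^2-2b^2)(\sigma+\tau)-3\sigma\tau\big).
\]
On the line $\tau=a^2$, direct computation gives
\begin{equation}\label{chi.derivatives}
\begin{aligned}
\chi_\sigma&=12a^2b^2-4b^2\sigma,&\qquad \chi_\tau&=-8a^2b^2-3a^4+6a^2\sigma-3\sigma^2,\\
\chi_{\sigma\sigma}&=-4b^2,&\chi_{\sigma\tau}&=6a^2-6\sigma .
\end{aligned}
\end{equation}
Consequently
\begin{equation}\label{chi.identity}
\chi_\sigma+2\sigma\chi_{\sigma\sigma}-2b^2\chi_{\sigma\tau}=0\qquad\text{on }\{\tau=a^2\}.
\end{equation}
Consider the shear
\[
\Psi(x,y,z)=\big(x,y,z+\epsilon\chi(|x|^2,|y|^2)\big)
\]
and the body
\[
K=\Psi(\overline{B_1})=\big\{|x|^2+|y|^2+\big(z-\epsilon\chi(|x|^2,|y|^2)\big)^2\le1\big\}.
\]
We define $\Phi(\nu)=\max_{\xi\in K}\xi\cdot\nu$.

The coefficients of $\chi$ are bounded independently of $k$. So on $B_2$, the polynomial defining $K$ differs from $|x|^2+|y|^2+z^2$ by $O(\epsilon)$ in every $C^l$ norm, uniformly in $k$. For small $\epsilon$, the body $K$ is therefore uniformly convex, has analytic boundary, and contains $0$ in its interior. Thus $\Phi$ is a real-analytic elliptic integrand. By the implicit function theorem, both $\Phi$ and the gauge function of $K$ differ from $1$ by at most $C(m)\epsilon$ in $C^m(\SSS^n)$. This gives Theorem~\ref{thm.example}(i).

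Let $Q$ be the square of the gauge function, so that $K=\{Q\le1\}$. It is positively two-homogeneous and of class $C^{1,1}$, and for small $\epsilon$ we have $D^2Q\le4I$. Finally, since $\chi(\tau,\sigma)=-\chi(\sigma,\tau)$, we have $\mathsf RK=K$, and so $\Phi\circ\mathsf R=\Phi$.

\subsection{The cones}
We write points of $\SSS^{k+1}\times\SSS^k$ as $q=(\omega,\omega_0,\theta)$, where $\omega,\theta\in\R^{k+1}$, $|\omega|^2+\omega_0^2=1$ and $|\theta|=1$. The link of the Lawson cone and its outer unit normal are
\[
P_0(q)=(a\omega,b\theta,a\omega_0),\qquad X_0(q)=(b\omega,-a\theta,b\omega_0).
\]
We set
\[
X=\Psi(X_0)\in\partial K,\qquad P=D\Psi(X_0)P_0 .
\]
Below, $\chi$ and its derivatives are evaluated at $(\sigma,a^2)$ with $\sigma=b^2|\omega|^2$. The gradient of $\chi(|x|^2,|y|^2)$ at $X_0$ is
\[
\Gamma=(2b\chi_\sigma\omega,\,-2a\chi_\tau\theta,\,0),
\]
and $D\Psi(X_0)\xi=\xi+\epsilon(\Gamma\cdot\xi)e_{n+1}$. By \eqref{chi.derivatives},
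\begin{equation}\label{P.formula}
P=\big(a\omega,b\theta,a\omega_0+\epsilon p(\sigma)\big),\qquad p(\sigma)=2ab\,(8a^2b^2+3a^4+6a^2\sigma-\sigma^2).
\end{equation}
Note that $1\le p\le C$ on $[0,b^2]$. Define
\[
E_1=\big\{r\big(a\omega,b\theta,a\omega_0+\epsilon p(b^2|\omega|^2)\big):\ r>0,\ |\omega|^2+\omega_0^2<1,\ |\theta|=1\big\},\qquad E_2=\mathsf RE_1 .
\]
The expression in the definition of $E_1$ is a diffeomorphism from $(0,\infty)\times\R^{k+2}\times\SSS^k$ onto $\{y\neq0\}$. So $E_1$ is an open cone, and $\partial E_1\setminus\{0\}=\{rP(q):r>0\}$ is smooth.

\begin{lemma}\label{tangent}
We have $dP=D\Psi(X_0)\,dP_0$. For small $\epsilon$, the outer normal $\nu$ of $E_1$ at $rP(q)$ is the outer normal of $K$ at $X(q)$. In particular, $X\cdot\nu=\Phi(\nu)$ and $DQ(X)\cdot P=0$.
\end{lemma}

\begin{proof}
We have $dP-D\Psi(X_0)\,dP_0=\epsilon(d\Gamma\cdot P_0)e_{n+1}$. Using $d\sigma=2b^2\omega\cdot d\omega$ and $\theta\cdot d\theta=0$, we compute
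\[
d\Gamma\cdot P_0=2ab\,(\omega\cdot d\omega)\big(\chi_\sigma+2\sigma\chi_{\sigma\sigma}-2b^2\chi_{\sigma\tau}\big),
\]
which vanishes by \eqref{chi.identity}. The vector $P_0$ and the image of $dP_0$ span $X_0^\perp$. Hence the tangent space of $\partial E_1$ at $rP$ is $D\Psi(X_0)X_0^\perp=T_X\partial K$. The two outer normals therefore agree up to sign, and both are within $O(\epsilon)$ of $X_0$.
\end{proof}

\subsection{The calibration}
We use the coordinates
\[
F(r,s,q)=r\big(P(q)+sX(q)\big),\qquad r>0,\quad|s|\le\tfrac12 .
\]
For small $\epsilon$, the map $F$ is an embedding. Indeed, its $y$-component is $r(b-sa)\theta$ with $b-sa\ge c>0$, and
\[
\frac{(x,z)}{|y|}=\frac{a+sb}{b-sa}\,(\omega,\omega_0)+\epsilon\,\Big(0,\frac{p+s\chi}{b-sa}\Big).
\]
The first term is a bi-Lipschitz map of $[-\frac12,\frac12]\times\SSS^{k+1}$ onto an annulus, with constants independent of $k$. The second term has Lipschitz constant $O(\epsilon)$. So $(s,\omega,\omega_0)$, and then $r$ and $\theta$, are determined by $F$ in a locally Lipschitz way.

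We have $dX_0=\frac ba\,dP_0$ along $\SSS^{k+1}$ and $dX_0=-\frac ab\,dP_0$ along $\SSS^k$. By Lemma~\ref{tangent} and the chain rule, the same relations hold between $dX$ and $dP$. Hence the Jacobian of $F$ is $r^nJ(s)j(q)$ for a smooth function $j>0$, where
\[
J(s)=\Big(1+\frac bas\Big)^{k+1}\Big(1-\frac abs\Big)^k .
\]
Recall that $(k+1)b^2=ka^2$, and that $\log(1+t)\ge t-t^2$ for $t\ge-\frac12$. For $|s|\le\frac14$ these give $\log J\ge-(2k+1)s^2$, and so
\begin{equation}\label{J.bound}
J(s)^2\ge1-2ns^2 .
\end{equation}

Let $s_0=1/(2\sqrt n)$ and $N_1=F(\{|s|\le s_0\})$. With $g(s)=1-4ns^2$, define
\[
Z_1=\frac1{J}\Big(\frac gr\,\partial_sF-\frac{g'}n\,\partial_rF\Big)=\frac{\big(1-(4n-8)s^2\big)X+8sP}{J(s)}\quad\text{on }N_1,
\]
and $Z_1=0$ elsewhere.

\begin{lemma}\label{calibration}
Let $\epsilon$ be small and $n\ge132$. Then $Z_1$ takes values in $K$, and $\Div Z_1=0$ on $\R^{n+1}$ in the sense of distributions. Moreover, $Z_1$ is smooth near $\partial E_1\setminus\{0\}$, and $Z_1\cdot\nu_{E_1}=\Phi(\nu_{E_1})$ on that set.
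\end{lemma}

\begin{proof}
On $N_1$, the number $\alpha=1-(4n-8)s^2$ lies in $(0,1]$. By Lemma~\ref{tangent} and homogeneity, $DQ(\alpha X)\cdot P=0$. We also have $D^2Q\le4I$ and, for small $\epsilon$, $|P|^2\le2$. Therefore
\[
Q(\alpha X+8sP)\le\alpha^2+256s^2\le1-(4n-264)s^2\le1-2ns^2 .
\]
With \eqref{J.bound}, this gives $Q(Z_1)\le1$.

In the interior of $N_1$, the formula for the divergence in coordinates gives
\[
r^nJ\,\Div Z_1=\partial_s\big(r^{n-1}g\big)-\partial_r\big(r^ng'/n\big)=0 .
\]
Since $g(\pm s_0)=0$, the field $Z_1$ is radial on $\partial N_1\setminus\{0\}$, and so tangent to it. Thus the extension by zero is divergence free in $\R^{n+1}\setminus\{0\}$. The origin is removable because $Z_1$ is bounded. The last assertion follows from Lemma~\ref{tangent}, since $Z_1=X$ for $s=0$.
\end{proof}

\begin{lemma}\label{disjoint}
Fix a small $\epsilon>0$, and let $N_2=\mathsf RN_1$. For all large $k$, the sets $\overline{E_1}\cup N_1$ and $\overline{E_2}\cup N_2$ meet only at the origin.
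\end{lemma}

\begin{proof}
Otherwise, for a sequence $k\to\infty$ the two sets contain a common unit vector $(x_k,y_k,z_k)$. Pass to a subsequence along which $(|x_k|,|y_k|,z_k)\to(\bar x,\bar y,\bar z)$. Since $s_0\to0$, membership in the first set gives
\[
(x_k,y_k,z_k)=r\big(a\omega,b\theta,a\omega_0+\epsilon p(b^2|\omega|^2)\big)+o(1),
\]
where $|\omega|^2+\omega_0^2\le1$, $|\theta|=1$ and $c\le r\le C$. As $a/b\to1$, we get $0<\bar y$ and $\bar x\le\bar y$. If $\bar x=\bar y$, then $|\omega|\to1$ and $\omega_0\to0$, so $\bar z>0$ because $p\ge1$. By symmetry, membership in the second set gives $\bar y\le\bar x$, and $\bar z<0$ in case of equality. These conclusions are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.example}]
Fix $\epsilon$ so small that (i) and the preceding lemmas hold, and then take $k$ large. Lemma~\ref{disjoint} gives (ii) and $E_1\cap E_2=\emptyset$.

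Put $Z_2=\mathsf R\circ Z_1\circ\mathsf R$. Since $\mathsf R$ is an orthogonal involution preserving $K$, Lemma~\ref{calibration} holds for $(E_2,Z_2)$. By Lemma~\ref{disjoint}, it also holds for $(E_1\cup E_2,Z_1+Z_2)$. Let $(E,Z)$ be any of the three pairs. The mollifications $Z^t$ of $Z$ are smooth and divergence free. They take values in the convex set $K$, so $Z^t\cdot\nu\le\Phi(\nu)$ for all $\nu$. If $E\triangle E'\ssubset W\ssubset\R^{n+1}$, the divergence theorem gives
\[
P_\Phi(E';W)\ge\int_{\partial^*E'\cap W}Z^t\cdot\nu_{E'}\,d\HH^n=\int_{\partial E\cap W}Z^t\cdot\nu_E\,d\HH^n .
\]
As $t\to0$, the right side tends to $P_\Phi(E;W)$ by dominated convergence. This proves (iii).

Finally, let $\Sigma=\partial(E_1\cup E_2)$. Its regular set has two components. Let $u=1$ on $\partial E_1\setminus\{0\}$ and $u=0$ on $\partial E_2$. The functions $u\min\{1,|\cdot|/t\}$ are Lipschitz on $\Sigma$, converge to $u$ as $t\to0$, and have Dirichlet integral $O(t^{n-2})$. They violate Theorem~\ref{thm.harnack}(i) at the origin, for any choice of constants. They also show that $u\in W^{1,2}_{\rm loc}(\Sigma)$ and $\nabla^\Sigma u=0$. So $Lu=0$, and $u$ violates Theorem~\ref{thm.harnack}(ii).
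\end{proof}

\end{document}
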